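\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\def\dd{\partial}
\def\OO{\mathcal O}
\def\cA{\mathcal A}
\def\KK{\mathfrak K}
\def\pp{\mathfrak p}
\def\qq{\mathfrak q}
\def\fa{\mathfrak a}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\MM{\mathbb M}
\def\ini{\operatorname{in}}

\title{An NIP division ring of infinite dimension over its centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct division rings of characteristic zero that are NIP and have infinite dimension over their centre. In positive characteristic no such ring exists, by a theorem of Milliet. Our examples are deformation quantisations of a differentially closed field $K$ with several commuting derivations. They are definable in the expansion of $K((h))$ by all $h$-adic limits of differential polynomials over $\QQ$, and we prove that this expansion is model complete and NIP. The main tool is a theorem on existence and uniqueness of principal realisations for an $h$-adic version of differential kernels.
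\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Model-theoretic tameness tends to make a division ring nearly commutative. Superstable division rings are commutative \cite{Cherlin}, and so are supersimple ones, by Pillay, Scanlon and Wagner \cite{PSW}. Hempel and Palac\'in \cite{HP} showed that a division ring which is superrosy, or has finite burden, has finite dimension over its centre. In positive characteristic no rank is needed: Milliet obtained the same conclusion first for stable division rings \cite{Milliet1}, and then for all NIP and NTP$_2$ division rings \cite{Milliet2}.

\smallskip

These results leave open whether an NIP division ring of characteristic zero must have finite dimension over its centre. To our knowledge, no counterexample was known even for NTP$_2$. We answer the question negatively.

\begin{theorem}\label{main}
For every field $k$ of characteristic zero and every $d\geq 1$, there is an NIP division ring that contains the Weyl algebra $A_d(k)$ and has infinite dimension over its centre.
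\end{theorem}

For $d=1$, take a large differentially closed field $(K,\dd,\dd')$ with two commuting derivations, and equip $K((h))$ with the product
$$a\star b=\sum_{n\geq 0}\frac{h^n}{n!}\,\dd'^{\,n}(a)\,\dd^n(b).$$
This is the classical composition rule for symbols of differential operators. Makar-Limanov used a product of this kind to build an algebraically closed skew field \cite{ML}. Our contribution is the proof of NIP. We work in a richer structure $\KK$, in which every series $\sum_n h^nf_n$ of differential polynomials $f_n$ over $\QQ$ is named as a function on $K[[h]]$.

\begin{theorem}\label{mainNIP}
For any finite number of commuting derivations, the theory of $\KK$ is model complete and NIP.
\end{theorem}

Without derivations, structures of this type go back to Denef and van den Dries \cite{DvdD,vdD}, from whom we take the use of Weierstrass division. Scanlon \cite{Scanlon} treated valued fields with one contractive derivation, and Rideau \cite{Rideau} proved NIP for certain analytic valued fields with an automorphism. Two further difficulties arise here. First, a single function such as $\star$ involves derivatives of all orders, and the rings of such functions are not Noetherian. It is then not even clear that, in a nonstandard model, the coefficients of a series have a least valuation. Second, with several derivations the equations satisfied by one element form an overdetermined system.

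\smallskip

We address both with a construction that resembles the method of kernels. That method was developed by Lando \cite{Lando} for one derivation and by Pierce \cite{Pierce} for several, and was extended to Lie-commuting and iterative operators by Dobrowolski and Le\'on S\'anchez \cite{DLS}, with whose treatment we share the use of minimal leaders. There an extension is described by finitely many relations, one for each minimal leader. Under a finite compatibility condition these have a unique \emph{principal realisation}, in which the remaining derivatives are generic. We introduce $h$-kernels, in which the relations are $h$-adic series and genericity refers either to the residue field or to a pseudo-Cauchy sequence in the sense of Kaplansky \cite{Kaplansky}. The compatibility conditions now hold only approximately. We make them exact by adjoining the normalised errors as new unknowns.

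\smallskip

Sections \ref{prelim} and \ref{normal} set up series and their normal forms. In Section \ref{kernels} we prove the realisation theorem for $h$-kernels. Theorem \ref{mainNIP} is proved in Section \ref{modeltheory}, and Theorem \ref{main} in Section \ref{ring}.

\smallskip

\noindent{\bf Conventions.} Fields have characteristic zero. We fix $m\geq1$ and commuting derivations $\Delta=\{\dd_1,\dots,\dd_m\}$, and $\theta$ ranges over their products. Tuples of variables are finite. We put $\mu=2^{\aleph_0}$. For background on NIP, see \cite{Simon}.

\section{Preliminaries and notation}\label{prelim}

\subsection{Differential algebra}
For a $\Delta$-field $k$, we write $k\{U\}$ for the ring of differential polynomials and $k[\Delta]$ for the left Noetherian ring of linear differential operators. A \emph{syzygy} of $A\in k[\Delta]^s$ is a tuple $B\in k[\Delta]^s$ with $B\cdot A:=\sum_iB_iA_i=0$. The syzygies are finitely generated, and they generate the syzygies of $A$ over any $\Delta$-field extension of $k$.

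\begin{fact}\label{facts}
Let $\pp\subset k\{U\}$ be a prime $\Delta$-ideal with generic zero $u$, and let $A\in k[\Delta]^s$.
\begin{enumerate}
\item For an orderly ranking, $\pp$ has a finite characteristic set $\Lambda$. The product $H$ of its initials and separants is not in $\pp$, and $\pp=[\Lambda]:H^\infty$. Call the derivatives of the leaders of $\Lambda$ the \emph{leaders of $\pp$}. If $\theta U_i$ is not a leader, then $\theta u_i$ is transcendental over the field generated over $k$ by the lower derivatives.
\item If $f\in\pp$ and all first partial derivatives of $f$ vanish at $u$, then $Sf\in[\Lambda]^2$ for some $S\notin\pp$.
\item If $k$ is differentially closed and $c\in k^s$, then $A\xi=c$ has a solution $\xi\in k$ if and only if $B\cdot c=0$ for all syzygies $B$.
\item Let $c$ be an $s$-tuple in an extension of $k$ with $B\cdot c\in k$ for all syzygies $B$. If $\zeta$ is $\Delta$-transcendental over $k\langle c\rangle$, then the ideal of $c+A\zeta$ over $k$ is generated by the polynomials $B\cdot U-B\cdot c$.
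\end{enumerate}
\end{fact}

For (1) see \cite[II.12 and IV.9]{Kolchin}. Part (2) is generic smoothness combined with (1). For (3) and (4), note that for an indeterminate $Z$ the ring $k\{AZ\}$ is the quotient of $k\{U_1,\dots,U_s\}$ by the forms $B\cdot U$, and that $k\{Z\}$ is a polynomial ring over it.

\subsection{The structure $\KK$}
Fix a differentially closed $\Delta$-field $K$ of $\Delta$-transcendence degree greater than $2^\mu$. Extend $\Delta$ coefficientwise to $K((h))$, and let $v$ be the $h$-adic valuation. Put
$$\cA(Y)=\QQ\{Y\}[[h]].$$
Each $f\in\cA(Y)$ defines a function on tuples from $K[[h]]$, which we extend by zero. These functions are closed under composition.

\begin{definition}
The structure $\KK$ is the field $K((h))$, with inversion, a predicate for $K[[h]]$, the map $\pi(x)=h^{v(x)}$ (with $\pi(0)=0$), and all the functions in the rings $\cA(Y)$. Its theory, in a language of size $\mu$, is denoted by $T$.
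\end{definition}

Let $M\models T$. A substructure $E$ of $M$ is a valued $\Delta$-subfield. We write $\OO_E$, $k_E$ and $\Gamma_E$ for its valuation ring, residue field and value group, and $\bar x$ for the residue of $x$. The maximal ideal of $\OO_E$ is $h\OO_E$. For $\gamma\in\Gamma_E$, the element of $\pi(E)$ of value $\gamma$ is denoted by $h^\gamma$; it is a constant. The group $\Gamma_M$ is a $\ZZ$-group, and $k_M$ is differentially closed, since this property is elementary \cite{McGrail}.

An \emph{$E$-series} is a function $y\mapsto f(e,y)$ on tuples from $\OO_M$, where $f\in\cA(P,Y)$ and $e$ is a tuple from $\OO_E$. Each monomial in the derivatives of $Y$ has a \emph{coefficient} in $\OO_E$. Taking residues gives the \emph{reduction} $\bar f\in k_E\{Y\}$.

In $\KK$, an element of $K\{Y\}[[h]]$ is determined by the function it induces. For fixed $f$ and $f'$, the assertion that $f(e,\cdot)=f'(e',\cdot)$ forces a given coefficient to agree is therefore a sentence of $T$. So in every model the coefficients of an $E$-series depend only on the function. The same holds for its formal partial derivatives, and for the series obtained by extracting the coefficient of a monomial in some of the variables. We refer to such arguments as \emph{transfer}.

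Three simple observations will be used without comment.
\begin{itemize}
\item If $y\equiv y'$ modulo $h^\gamma$, then $f(y)\equiv f(y')$ modulo $h^\gamma$.
\item If $p\in\OO_E\{Y\}$ lifts $\bar f$, then $f=p+hq$ for an $E$-series $q$.
\item If a subring $\OO'\subseteq\OO_M$ is closed under the functions in $\cA$, then $1+h\OO'$ consists of units of $\OO'$.
\end{itemize}

\begin{lemma}[Division]\label{division}
Fix a ranking, and a finite set $V$ of derivatives with a monomial order. Let $g_1,\dots,g_n$ be $E$-series, each having a reduction of one of the following forms:
\begin{enumerate}
\item[(a)] $\ell-p$, where $\ell$ is a derivative, no $\theta\ell$ lies in $V$, and $p$ involves only derivatives below $\ell$;
\item[(b)] $\nu-p$, where $\nu$ is a monomial in $V$ and $p$ is a combination of smaller monomials in $V$.
\end{enumerate}
Call a monomial \emph{reduced} if it is divisible by none of the $\theta\ell$ and none of the $\nu$. For every $E$-series $f$ there is an $E$-series $r$, involving only reduced monomials, that agrees with $f$ at all common zeros of the $g_i$.
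\end{lemma}
\begin{proof}
Write $f=F(e,Y)$ and $g_i=g_i^0(e,Y)+hq_i(e,Y)$. Here $g_i^0\in\QQ\{P,Y\}$ has the shape (a) or (b), with the coefficients of $p$ replaced by variables from $P$. Every polynomial in $\QQ\{P,Y\}$ is congruent modulo $[g_1^0,\dots,g_n^0]$ to one with reduced monomials: first eliminate the $\theta\ell$, highest first, and then divide by the polynomials of type (b). Hence $F=r_0+s_0+hF_1$, where $r_0$ is such a polynomial, $s_0$ lies in the $\Delta$-ideal generated by the $g_i^0+hq_i$, and $F_1\in\cA(P,Y)$. Repeat with $F_1$, and so on, and put $r=\sum_j h^jr_j$. Then $F$ and $r$ agree at the common zeros of the $g_i^0+hq_i$ in $\KK$, hence in $M$ by transfer.
\end{proof}

\section{A notion of normality}\label{normal}

We continue to work in a model $M$ of $T$.

\begin{definition}
A substructure $E$ is \emph{normal} if $\Gamma_E$ is a $\ZZ$-group and every nonzero $E$-series equals $h^\gamma f'$, where $\gamma\in\Gamma_E$ and $f'$ is an $E$-series with $\bar f'\neq0$.
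\end{definition}

Unions of chains of normal substructures are normal. We will show in Theorem~\ref{allnormal} that $M$ itself is normal.

\subsection{Constants and values}

\begin{lemma}\label{constants}
The field $E$ of $\Delta$-constants of $M$ is a normal substructure, and $\Gamma_E=\Gamma_M$.
\end{lemma}
\begin{proof}
Only normalisation needs proof, and we argue as in \cite{DvdD}. An $E$-series can be written as $f(e,Y)$ with $f=\sum_\nu c_\nu\nu$, where $\nu$ ranges over monomials and the $c_\nu\in\QQ[P][[h]]$ tend to $0$. This ring is Noetherian, so finitely many coefficients $c_1,\dots,c_n$ generate the ideal of all the $c_\nu$. By the Artin--Rees lemma, $c_\nu=\sum_ib_{\nu i}c_i$ with $b_{\nu i}\to0$. Thus $f=\sum_ic_if_i$ with $f_i\in\cA(P,Y)$. If $f(e,Y)\neq0$, let $\gamma=\min_iv(c_i(e))$. Then $h^{-\gamma}f(e,Y)$ is an $E$-series with a unit coefficient.
\end{proof}

\begin{lemma}\label{value}
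Let $E$ be normal, let $\gamma\in\Gamma_M\setminus\Gamma_E$, and let $\Gamma'$ be the pure closure of $\Gamma_E+\ZZ\gamma$ in $\Gamma_M$. The substructure generated by $E$ and $h^{\Gamma'}$ is normal, with value group $\Gamma'$ and residue field $k_E$.
\end{lemma}
\begin{proof}
The group $\Gamma'$ is an increasing union of groups $\Gamma_E+\ZZ\gamma'$. So it suffices to prove normalisation for the substructure generated by $E$ and $h^\gamma$, and to see that it has value group $\Gamma_E+\ZZ\gamma$ and residue field $k_E$.

For $\delta_1<\gamma<\delta_2$ with $\delta_i\in\Gamma_E$, put $t_1=h^{\gamma-\delta_1}$ and $t_2=h^{\delta_2-\gamma}$, omitting $t_i$ if there is no such $\delta_i$. Let $\OO'$ be the ring of all values $f(t_1,t_2)$ of $E$-series, for all choices of the $\delta_i$. It is closed under the functions in $\cA$. If $0\leq\alpha\in\Gamma_E+\ZZ\gamma$, then division with remainder in $\Gamma_E$ shows that $h^\alpha$ is an element of $\OO_E$ times a power of some $t_i$. So $h^\alpha\in\OO'$.

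Let $f(X_1,X_2,W)$ be an $E$-series. Dividing by the $\dd_jX_i$ and by $X_1X_2-h^{\delta_2-\delta_1}$ gives
$$f(t_1,t_2,W)=f_1(t_1,W)+t_2f_2(t_2,W),$$
where no proper derivative of $X_i$ occurs in $f_i$. If $f_1\ne0$, write $f_1=h^\alpha f_1'$ with $\bar f_1'\neq0$, and let $j$ be the least exponent of $X_1$ in $\bar f_1'$. Then
$$f_1'(t_1,W)=\sum_{i<j}t_1^if_{1i}(W)+t_1^jf_{1j}(t_1,W),\qquad \bar f_{1j}(0,W)\neq0.$$
Normalise the nonzero $f_{1i}$ with $i<j$, and treat $f_2$ in the same way. This writes $f(t_1,t_2,W)$ as a finite sum of terms $h^{\alpha_i+i\gamma}g_i(W)$, for distinct $i\in\ZZ$, where $\alpha_i\in\Gamma_E$ and $g_i$ is a series over $\OO'$ with nonzero reduction in $k_E\{W\}$. The exponents are distinct, as $\Gamma_E$ is pure. If the sum is not empty, factoring out the least exponent normalises it.

When $W$ is empty, this shows that each nonzero element of $\OO'$ has the form $h^\alpha(c+hx)$, with $\alpha\in\Gamma_E+\ZZ\gamma$, $c\in\OO_E^\times$ and $x\in\OO'$. Hence the fraction field of $\OO'$ is a substructure with valuation ring $\OO'$, and it has the required properties.
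\end{proof}

\subsection{Cuts and their leaders}
Let $E$ be normal. A \emph{cut} over $E$ is a family $(e_\delta)_{\delta\in C}$ in $E$, indexed by a nonempty initial segment $C$ of $\Gamma_E$ with no largest element, such that $v(e_{\delta'}-e_\delta)>\delta$ for $\delta<\delta'$. It gives nested balls $D_\delta=e_\delta+h^\delta\OO_M$, with coordinates $Z_\delta=(y-e_\delta)/h^\delta$.

A \emph{germ} is a function $c\cdot g(Z_\delta,W)$ on some $D_\delta\times\OO_M^n$, where $c\in E$ and $g$ is an $E$-series. We identify it with its restrictions to smaller balls. By normality, a nonzero germ $f$ can be written on each sufficiently small $D_\delta$ as
$$f=h^{v_\delta(f)}f_\delta(Z_\delta,W),\qquad 0\neq\bar f_\delta\in k_E\{Z,W\}.$$

\begin{lemma}\label{initial}
For a nonzero germ $f$, the polynomial $\bar f_\delta$ is independent of $\delta$ for large $\delta$. It is then homogeneous in $Z$, of degree $j$ say, and $v_\delta(f)-j\delta$ is constant.
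\end{lemma}
\begin{proof}
Let $j$ be the least degree in $Z$ that occurs in $\bar f_\delta$, and let $\delta'=\delta+\alpha>\delta$. We have $f_\delta(e+h^\alpha Z,W)=h^\beta f_{\delta'}(Z,W)$, where $e\in h\OO_E$ and $\beta=v_{\delta'}(f)-v_\delta(f)$. We claim that $\deg_Z\bar f_{\delta'}\leq j$, and that in case of equality $\beta=j\alpha$ and the parts of degree $j$ of the two reductions agree. The lemma follows, since the degrees must stabilise.

By transfer we may check the claim in $\KK$. Translation by $e$ does not change the reduction. Substituting $h^\alpha Z$ then multiplies the part of degree $i$ by $h^{i\alpha}$. So the part of degree $j$ has valuation exactly $j\alpha$, and the higher parts have greater valuation.
\end{proof}

We call this polynomial the \emph{initial form} $\ini(f)$. Let $\fa$ consist of $0$ and the initial forms of degree one of germs in $y$ alone. Such a germ can be scaled so that $v_\delta(f)=\delta$ for all large $\delta$, and it follows that $\fa$ is a $k_E[\Delta]$-module. Fix a ranking. The \emph{leaders of the cut} are the leaders of the nonzero elements of $\fa$. By Dickson's lemma they are the derivatives of finitely many minimal ones.

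\begin{lemma}\label{noleader}
If no leader of the cut occurs in $\ini(f)$, then $\ini(f)$ does not involve $Z$.
\end{lemma}
\begin{proof}
Suppose $\ini(f)$ has degree $j\geq1$ in $Z$. By extracting the coefficient of a monomial in $W$ and taking $j-1$ partial derivatives, we obtain from it a nonzero linear form in which no leader occurs. These operations commute with restriction to smaller balls, up to powers of $h$. Applied to $f$, they therefore give a germ having this linear form as its initial form. This contradicts the definition of the leaders.
\end{proof}

\section{$h$-kernels}\label{kernels}

\subsection{Definitions}
Let $E$ be normal. In the following definition the cut may be absent. In that case $y$ and $Z$ are omitted, a germ is an $E$-multiple of an $E$-series, and its initial form is its reduction after normalisation.

\begin{definition}\label{defkernel}
An \emph{$h$-kernel} over $E$ consists of a cut, a prime $\Delta$-ideal $\pp\subset k_E\{U\}$, and a finite set $\chi$ of nonzero germs in $(y,U)$, subject to two conditions. Let $\qq$ be the $\Delta$-ideal generated by the initial forms of $\chi$.
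\begin{enumerate}
\item[(K1)] Each minimal leader of the cut is the leader of an element of $\fa\cap\qq$.
\item[(K2)] For each $p\in\pp$ there is $S\in k_E\{U\}\setminus\pp$ with $Sp\in\qq$.
\end{enumerate}
A \emph{principal realisation} is a zero $(a,u)$ of $\chi$ such that $a$ lies in every $D_\delta$ and $\bar u$ is a generic zero of $\pp$ over $k_E$.
\end{definition}

\begin{proposition}\label{principal}
The substructure generated by $E$ and a principal realisation $(a,u)$ is normal, with value group $\Gamma_E$ and residue field $k_E\langle\bar u\rangle$.
\end{proposition}
\begin{proof}
Put $z_\delta=(a-e_\delta)/h^\delta$. For $S\in\OO_E\{U\}$ with $\bar S\notin\pp$, put $w_S=S(u)^{-1}$. Let $\OO'$ be the set of all values $f(z_\delta,u,w_S)$ of $E$-series. Increasing $\delta$, or replacing $S$ by a multiple, only enlarges the set of values. So $\OO'$ is a ring closed under the functions in $\cA$.

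\begin{claim}\label{compute}
Let $f(Z,U,X,W)$ be an $E$-series. As a function of $W$, $f(z_\delta,u,w_S,W)$ is either zero or equal to $h^\gamma f'(z_{\delta'},u,w_{S'},W)$, where $\gamma\in\Gamma_E$ and $f'$ is an $E$-series whose reduction does not involve $Z$ and satisfies $\bar f'(\bar u,\bar w_{S'},W)\ne0$.
\end{claim}

Take $\Lambda$ and $H$ as in Fact \ref{facts}(1). By (K2) there is $S_0\notin\pp$ with $S_0\Lambda\subseteq\qq$. We may assume that $S_0H$ divides $\bar S$. Then the $\Delta$-ideal $\pp'$ of $(\bar u,\bar w_S)$ is generated by $S_0\Lambda$ and $X\bar S-1$. Hence each element of $\pp'$, like each element of $\qq$, is for large $\delta$ the reduction of an $E$-series vanishing at $(z_\delta,u,w_S)$.

Let $n$ bound the orders of $\Lambda$ and $S$. Extend the ranking by giving $\theta X$ order $n+\operatorname{ord}\theta$ and placing it above the derivatives of $U$ of that order. Let $V$ consist of $X$ and the derivatives of $U$ of order at most $n$. The ideal $\pp'$ contains:
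\begin{itemize}
\item the polynomials $\dd_jX+X^2\dd_j\bar S$;
\item for each leader $\ell$ of $\pp$ of order $n+1$, a polynomial $\ell-p$ with $p$ below $\ell$, obtained by differentiating an element of $\Lambda$ and inverting its separant by means of $X$;
\item a monic Gr\"obner basis of $\pp'\cap k_E[V]$.
\end{itemize}
To these add the linear forms given by (K1), made monic. After increasing $\delta$, Lemma \ref{division} lets us replace $f$ by a series with only reduced monomials.

If its germ is zero, we are done. Otherwise its initial form also has only reduced monomials, because restriction to a smaller ball replaces each $\theta Z$ by an affine function of the same $\theta Z$. By Lemma \ref{noleader} the initial form does not involve $Z$. Every leader of $\pp$ of order greater than $n$ is a derivative of one of order $n+1$. So by Fact \ref{facts}(1), the values at $(\bar u,\bar w_S)$ of the reduced monomials in $U$ and $X$ are linearly independent over $k_E$. This proves the claim.

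When $W$ is empty, the claim shows that each nonzero element of $\OO'$ has the form $h^\gamma(S_1(u)w_S^i+hx)$, with $\gamma\in\Gamma_E$, $\bar S_1\notin\pp$ and $x\in\OO'$. The second factor is a unit of $\OO'$. So the fraction field of $\OO'$ is the generated substructure, its valuation ring is $\OO'$, and the claim gives the remaining assertions.
\end{proof}

\subsection{Two constructions}
We attach an $h$-kernel to an element of $M$ in two situations. In general the kernel is realised by a generic perturbation of the element.

\begin{construction}[Residual kernels]\label{residual}
Let $z\in\OO_M$ and $L=k_E\langle\bar z\rangle$. Lift a characteristic set of the ideal of $\bar z$ over $k_E$ to a tuple $G\in\OO_E\{Y\}^s$. Let $A\in L[\Delta]^s$ be the linearisation of $\bar G$ at $\bar z$, and take finitely many nonzero generators $B$ of its syzygies.

After clearing denominators, each $B$ comes from a tuple $\tilde B(Y)$ of operators with coefficients in $\OO_E\{Y\}$. The reduction of $\tilde B\cdot G$ vanishes at $\bar z$, together with its first partial derivatives. By Fact \ref{facts}(2), after scaling $B$ again there is an identity
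\begin{equation}\label{resid}
\tilde B(Y)\cdot G(Y)=Q_B(Y,G(Y))+hR_B(Y).
\end{equation}
Here $Q_B$ and $R_B$ are differential polynomials over $\OO_E$, and every term of $Q_B$ has degree at least two in the second argument. We use no cut, and the variables $(Y,U)$. Let $\chi$ consist of
$$G_i(Y)-hU_i\qquad\text{and}\qquad\tilde B(Y)\cdot U-h^{-1}Q_B(Y,hU)-R_B(Y).$$
By \eqref{resid}, the second family vanishes wherever the first does. In particular the residue $c$ of $G(z)/h$ satisfies $B\cdot c=\bar R_B(\bar z)\in L$.

Suppose $\zeta\in\OO_M$ has residue $\Delta$-transcendental over $L\langle c\rangle$. Put $z_1=z+h\zeta$ and $u=G(z_1)/h$, and let $\pp$ be the ideal of $(\bar z,\bar u)$ over $k_E$. We have $\bar u=c+A\bar\zeta$. By Fact \ref{facts}(4), the $\Delta$-ideal of $\bar u$ over $L$ is generated by the $B\cdot U-\bar R_B(\bar z)$. Clearing denominators and using Fact \ref{facts}(1) gives (K2). So we have an $h$-kernel with principal realisation $(z_1,u)$.
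\end{construction}

\begin{construction}[Limit kernels]\label{limit}
Let $a$ lie in all the balls of a cut over $E$. Choose germs $G_1(y),\dots,G_s(y)$ with linear initial forms $A_iZ$, whose leaders are the minimal leaders of the cut. After scaling them and making an affine change of $y$, we may assume the following: $0\in C$, $e_0=0$, and for all $\delta\geq0$ in $C$ the germ $G_i$ has $v_\delta(G_i)=\delta$ and reduction $A_iZ$ on $D_\delta$. Put
$$\gamma=\min_iv(G_i(a)).$$
Then $\gamma>C$. We assume that $\gamma\in\Gamma_E\cup\{\infty\}$.

Take finitely many nonzero generators $B$ of the syzygies of $A$, with lifts $\tilde B$ over $\OO_E$. The series $\tilde B\cdot G$ has reduction zero. Divide $h^{-1}\tilde B\cdot G$ by the series $G_i(y)-X_i$, with $X$ ranked below $y$. This gives an identity
\begin{equation}\label{limid}
\tilde B\cdot G(y)=h\,r_B(y,G(y))\qquad(y\in\OO_M),
\end{equation}
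where no leader of the cut occurs in the $E$-series $r_B(y,X)$. Evaluating at $a$ gives $v(hr_B(a,0))\geq\gamma$. By Lemma \ref{noleader}, the germ $r_B(y,0)$ is zero or has constant initial form. Therefore
\begin{equation}\label{small}
v_\delta(hr_B(y,0))\geq\gamma\quad\text{for all large }\delta,
\end{equation}
where $v_\delta(0)=\infty$.

If $\gamma=\infty$, which includes the case $s=0$, take $U$ empty and $\chi=\{G_1,\dots,G_s\}$. Then $a$ itself is a principal realisation.

If $\gamma<\infty$, let $\chi$ consist of
$$G_i(y)-h^\gamma U_i\qquad\text{and}\qquad\tilde B\cdot U-h^{1-\gamma}r_B(y,h^\gamma U).$$
By \eqref{limid}, the second family vanishes wherever the first does. The first has initial forms $A_iZ$, which gives (K1). As $h^\gamma$ is a constant, $r_B(y,h^\gamma U)-r_B(y,0)$ is $h^\gamma$ times an $E$-series. So by \eqref{small} the second family has initial forms $B\cdot U-\beta_B$ with $\beta_B\in k_E$. In particular the residue $c$ of $h^{-\gamma}G(a)$ satisfies $B\cdot c=\beta_B$.

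Suppose $\zeta\in\OO_M$ has residue $\Delta$-transcendental over $k_E\langle c\rangle$. Put $a_1=a+h^\gamma\zeta$ and $u=h^{-\gamma}G(a_1)$. Then $\bar u=c+A\bar\zeta$, and by Fact \ref{facts}(4) its $\Delta$-ideal $\pp$ is generated by the $B\cdot U-\beta_B$. So (K2) holds, and $(a_1,u)$ is a principal realisation.
\end{construction}

Call an extension of a normal substructure a \emph{step} if it is as in Lemma \ref{value}, or is generated by a principal realisation of a residual or limit kernel. A \emph{tower} is a continuous well-ordered chain of steps with a last term. All its terms are normal.

\begin{proposition}\label{tower}
Let $E\subseteq F$ be substructures of $M$, with $E$ normal and $\Gamma_F$ a $\ZZ$-group. Suppose that the $\Delta$-transcendence degree of $k_F$ over $k_E$ exceeds $|\Gamma_F|$. Then every finite tuple from $F$ lies in the last term of a tower that starts at $E$ and is contained in $F$.
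\end{proposition}
\begin{proof}
By Lemma \ref{value} we first arrange that $\Gamma_E=\Gamma_F$. Let $a\in F$. As long as the current term $E'$ does not contain $a$, consider the initial segment
$$C=\{v(a-e):e\in E'\}$$
of $\Gamma_F$.

If $C$ has a largest element $\delta=v(a-e)$, apply Construction \ref{residual} to $z=(a-e)/h^\delta$. The next term contains $e+h^\delta z_1$, and $v(a-e-h^\delta z_1)=\delta+1$. If $C$ has no largest element, choose $e_\delta\in E'$ with $v(a-e_\delta)>\delta$ for each $\delta\in C$, and apply Construction \ref{limit}. The next term contains $a$, or an element $a_1$ with $v(a-a_1)=\gamma>C$.

So $C$ grows at every step, and the process stops before stage $|\Gamma_F|^+$. Each step adds finitely many generators to the residue $\Delta$-field. Hence a suitable $\zeta$ is always available in $F$, and the hypothesis still holds when we turn to the next entry of the tuple.
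\end{proof}

\begin{theorem}\label{allnormal}
Every model of $T$ is normal.
\end{theorem}
\begin{proof}
Let $f(e,Y)$ be a nonzero series over a model. For a fixed $f'\in\cA(P',Y)$, the existence of $\gamma$ and $e'$ such that $f(e,Y)=h^\gamma f'(e',Y)$ and $f'(e',Y)$ has nonzero reduction is a first-order property of $e$. So we may replace $e$ by any tuple of the same type. As the language has size $\mu$, we can find one in an ultrapower $M$ of $\KK$ with index set of size $\mu$. Then $|\Gamma_M|\leq2^\mu$, while $k_M\supseteq K$ has larger $\Delta$-transcendence degree. By Lemma \ref{constants} and Proposition \ref{tower} with $F=M$, the tuple $e$ lies in a normal substructure of $M$.
\end{proof}

\subsection{Realisations of $h$-kernels}
By Theorem \ref{allnormal}, in any model a series whose coefficients all vanish is zero. The coefficients of $f(e,Y)$ are terms in $e$. So an embedding $\phi$ of a substructure $E$ into a model of $T$ preserves and reflects all identities between $E$-series. In particular, if $E$ is normal then so is $\phi(E)$, and $\phi$ transports cuts, initial forms and $h$-kernels, as well as \eqref{resid}, \eqref{limid} and \eqref{small}.

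\begin{theorem}\label{realisation}
Let $E$ be normal, and let $(a,u)$ be a principal realisation of a residual or limit kernel over $E$, with prime $\pp$. Let $\phi$ embed $E$ into an $|E|^+$-saturated model $N$ of $T$.
\begin{enumerate}
\item Every generic zero of $\phi(\pp)$ in $k_N$ equals $\bar u'$ for some principal realisation $(a',u')$ in $N$ of the transported kernel.
\item For every principal realisation $(a',u')$ of the transported kernel, $\phi$ extends to an embedding of the substructure generated by $E$ and $(a,u)$ that sends $(a,u)$ to $(a',u')$.
\end{enumerate}
\end{theorem}
\begin{proof}
(2) The proof of Claim \ref{compute} decides whether $f(z_\delta,u,w_S)$ is zero, and computes its valuation if it is not. It uses only identities between $E$-series, sentences of $T$, and the conditions defining a principal realisation. So it gives the same answer for $(a',u')$. Sending each such value to the corresponding value at $(a',u')$ is therefore well defined and preserves valuations. It respects the functions in $\cA$, because series are closed under composition.

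\smallskip

(1) We suppress $\phi$ and consider the two constructions in turn.

\smallskip

\noindent{\bf Case 1.} The kernel is residual. Let $(\eta,\upsilon)$ be the given generic zero, and let $z'$ be any lift of $\eta$. By \eqref{resid}, the residue $c'$ of $G(z')/h$ satisfies $B\cdot c'=\bar R_B(\eta)=B\cdot\upsilon$ for each $B$. By Fact \ref{facts}(3) there is $\xi\in\OO_N$ with $A\bar\xi=\upsilon-c'$. Then $z'+h\xi$ and $G(z'+h\xi)/h$ form the required realisation.

\smallskip

\noindent{\bf Case 2.} The kernel is a limit kernel. Take $\delta\geq0$ large enough for \eqref{small}. In $N$ we have \eqref{limid}, the fact that $G$ has reduction $AZ$, and:
\begin{itemize}
\item $v(G(e_\delta))\geq\delta$;
\item $v(hr_B(y,0))\geq\gamma$ for all $y\in D_\delta$ and each $B$;
\item every tuple $c$ in the residue field with $B\cdot c=0$ for each $B$ has the form $A\xi$.
\end{itemize}
We claim that these imply the existence of $y\in D_\delta$ with $v(G(y))\geq\gamma$. The implication is first-order in the parameters, so we check it in $\KK$. Start with $y=e_\delta$. Suppose $y\in D_\delta$ and $v(G(y))\geq n$, where $\delta\leq n<\gamma$. Then
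$$\tilde B\cdot G(y)\equiv hr_B(y,0)\equiv0\pmod{h^{n+1}}.$$
So the residue of $h^{-n}G(y)$ equals $A\xi$ for some $\xi\in K$, and $v(G(y-h^n\xi))\geq n+1$. Iterating proves the claim; if $\gamma=\infty$, we pass to the $h$-adic limit.

By saturation, some $a'\in N$ lies in every $D_\delta$ and satisfies $v(G(a'))\geq\gamma$. If $\gamma=\infty$ we are done. Otherwise let $\upsilon$ be the given generic zero, and let $c'$ be the residue of $h^{-\gamma}G(a')$. Then $B\cdot c'=\beta_B=B\cdot\upsilon$ for each $B$. Choose $\xi\in\OO_N$ with $A\bar\xi=\upsilon-c'$, replace $a'$ by $a'+h^\gamma\xi$, and put $u'=h^{-\gamma}G(a')$.
\end{proof}

\section{Model-theoretic properties of $\KK$}\label{modeltheory}

Let $\MM$ be a monster model of $T$.

\begin{lemma}\label{reach}
Let $N\prec\MM$ be small and let $E\subseteq N$ be normal. Every finite tuple from $N$ lies in the last term of a small tower over $E$ whose value groups are contained in $\Gamma_N$.
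\end{lemma}
\begin{proof}
By Theorem \ref{allnormal}, $N$ is normal. An element with $\Delta$-transcendental residue is a principal realisation of the kernel with no cut, $\pp=0$ and $\chi=\emptyset$. By Proposition~\ref{principal}, adjoining $|N|^+$ such elements successively gives $F\supseteq N$ with $\Gamma_F=\Gamma_N$. Now apply Proposition \ref{tower}.
\end{proof}

\begin{theorem}\label{elementary}
Every isomorphism between small normal substructures of $\MM$ is an elementary map. In particular, $T$ is model complete.
\end{theorem}
\begin{proof}
We show that these maps form a back-and-forth system. By Lemma \ref{reach}, it suffices to extend an embedding $\phi:E\to\MM$ along one step; the image is then automatically normal. For the steps given by kernels this is Theorem \ref{realisation}.

For a step as in Lemma \ref{value}, model completeness of Presburger arithmetic extends the induced map on $\Gamma_E$ to an embedding of $\Gamma'$. The proof of that lemma computes valuations using only identities between $E$-series and the ordered group $\Gamma'$. So $\phi$ extends, exactly as in Theorem \ref{realisation}(2).

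Model completeness now follows from Theorem \ref{allnormal}.
\end{proof}

The usual transfer theorems for NIP in valued fields, such as \cite{JS}, require formulas describing immediate extensions that are already known to be NIP. We argue differently, by making all the cuts in a tower have small cofinality. Claim \ref{short} below is an instance of known results on chains in Ehrenfeucht--Mostowski models (see \cite{CP}); we include a proof.

\begin{theorem}\label{nip}
The theory $T$ is NIP.
\end{theorem}
\begin{proof}
Fix a dense linear order $J$ without endpoints, with $|J|>\mu$ and with a dense subset of size at most $\mu$. For instance, take the lexicographic power $\QQ^\nu$, where $\nu$ is the least cardinal with $2^\nu>\mu$. Then $J$ has no strictly monotone sequence of length $\mu^+$. Order $I=J\times\{0,1\}$ lexicographically.

Suppose $\varphi(x,y)$ has the independence property. Work in a Skolemisation of $T$, whose language has size $\mu$. By Ramsey's theorem and compactness, there are an indiscernible sequence $(a_i)_{i\in I}$ and a tuple $b$ such that:
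\begin{itemize}
\item $\varphi(a_i,b)$ holds exactly when $i\in J\times\{0\}$;
\item the sequence of pairs $(a_{(j,0)},a_{(j,1)})_{j\in J}$ is indiscernible over $b$.
\end{itemize}
Let $M$ be the Skolem hull of the $a_i$, and let $N$ be the Skolem hull of the $a_i$ and $b$. In the original language we have $M\prec N\prec\MM$.

\begin{claim}\label{short}
$\Gamma_N$ has no strictly monotone sequence of length $\mu^+$.
\end{claim}
\begin{proof}
Suppose there is one. We may assume it is increasing and, after thinning, that its terms are $v(\tau(\bar\jmath_\alpha))$, where $\tau$ is a single Skolem term over $b$ applied to the pairs indexed by an increasing tuple $\bar\jmath_\alpha$. Thinning again, we may assume that the coordinates lie in fixed disjoint open intervals, and that each is constant or injective as a function of $\alpha$. Fix the constant ones, and let $n\geq1$ be the number of the others.

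Consider tuples $\bar\jmath,\bar\jmath'$ from these intervals that differ in all $n$ coordinates. By indiscernibility, whether $v(\tau(\bar\jmath))<v(\tau(\bar\jmath'))$ depends only on the vector in $\{+,-\}^n$ that compares their coordinates. Let $\Sigma$ be the set of vectors for which it holds. It is nonempty and contains no pair of opposite vectors.

Let $\varepsilon,\varepsilon'\in\Sigma$, and let $\varepsilon''$ agree with them wherever they agree with each other. Coordinate by coordinate, we can choose $\bar\jmath,\bar\jmath',\bar\jmath''$ such that $(\bar\jmath,\bar\jmath')$, $(\bar\jmath',\bar\jmath'')$ and $(\bar\jmath,\bar\jmath'')$ have vectors $\varepsilon$, $\varepsilon'$ and $\varepsilon''$. So $\varepsilon''\in\Sigma$. If both signs occurred in $\Sigma$ in every coordinate, we could change signs one at a time and obtain $\Sigma=\{+,-\}^n$, which is impossible. Hence some coordinate has constant sign on $\Sigma$. That coordinate of $\bar\jmath_\alpha$ is strictly monotone in $\alpha$, contrary to the choice of $J$.
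\end{proof}

The \emph{trace} of a formula $\psi(x)$ is the set $\{i\in I:\MM\models\psi(a_i)\}$. Call a substructure $E\supseteq M$ \emph{thin} if the trace of every formula over $E$ is a union of at most $\mu$ convex subsets of $I$. By indiscernibility in the Skolem language, $M$ is thin. Unions of chains of thin substructures are thin.

\begin{claim}\label{thin}
If $E$ is thin and $E\subseteq E'$ is a step with $\Gamma_{E'}\subseteq\Gamma_N$, then $E'$ is thin.
\end{claim}
\begin{proof}
We write each trace over $E'$ as a union of at most $\mu$ traces over $E$. Note that all the $a_i$ lie in $E$.

\smallskip

\noindent{\bf Case 1.} The step is as in Lemma \ref{value}. Then $E'$ is contained in the definable closure of $E$ and $h^\gamma$, so we consider a formula $\psi(x,h^\gamma)$ with $\psi$ over $E$. By Theorem \ref{elementary} and its proof, the type of $h^\gamma$ over $E$ is implied by $\pi(y)=y\neq0$ and the Presburger type of $\gamma$ over $\Gamma_E$. By Claim \ref{short}, the latter is given by countably many congruences and at most $\mu$ inequalities. By compactness, the trace of $\psi(x,h^\gamma)$ is the union of the traces of $\forall y\,(\sigma(y)\to\psi(x,y))$, where $\sigma$ ranges over the finite conjunctions of these conditions.

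\smallskip

\noindent{\bf Case 2.} The step is generated by a principal realisation $(a,u)$ of a kernel with data $\pp$ and $\chi$. Consider a formula $\psi(x,a,u)$ with $\psi$ over $E$. Let $\Lambda$ be a characteristic set of $\pp$, and let $\sigma_\delta(y,U)$ say that $y\in D_\delta$, that $\chi$ vanishes at $(y,U)$, and that $\Lambda(\bar U)=0$. By Claim \ref{short}, we can let $\delta$ range over a cofinal subset of $C$ of size at most $\mu$. If there is no cut, there is just one such formula.

By Theorems \ref{realisation}(2) and \ref{elementary}, all principal realisations have the same type over $E$. This type is therefore implied by the $\sigma_\delta$ and the conditions $q(\bar U)\neq0$ for $q\in k_E\{U\}\setminus\pp$. Let $\psi_{\delta,n}(x)$ be the following statement:
\begin{quote}
there is $q\in k_\MM\{U\}\setminus\pp k_\MM\{U\}$, of order and degree at most $n$, such that $\psi(x,y,U)$ holds whenever $\sigma_\delta(y,U)$ holds and $q(\bar U)\neq0$.
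\end{quote}
It is a formula over $E$, since membership of $q$ in $\pp k_\MM\{U\}$ is a linear condition over $k_E$ on finitely many coefficients.

If $\psi(a_i,a,u)$ holds, then so does some $\psi_{\delta,n}(a_i)$, by compactness. Conversely, suppose $q$ witnesses $\psi_{\delta,n}(a_i)$. The ideal $\pp k_\MM\{U\}$ is radical, and its minimal primes are $\Delta$-ideals lying over $\pp$. So by saturation, $q$ is nonzero at some generic zero of $\pp$ over $k_E$. By Theorem \ref{realisation}(1), this zero comes from a principal realisation $(a',u')$. Then $\psi(a_i,a',u')$ holds, and hence so does $\psi(a_i,a,u)$. Thus the trace of $\psi(x,a,u)$ is the union of the traces of the $\psi_{\delta,n}$.
\end{proof}

The model $M$ is normal, so Lemma \ref{reach} gives a tower over $M$ whose last term contains $b$. By Claim \ref{thin}, this term is thin. But the trace of $\varphi(x,b)$ is $J\times\{0\}$, which has more than $\mu$ elements and contains no convex subset of $I$ with two points. This is a contradiction.
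\end{proof}

Theorems \ref{elementary} and \ref{nip} together give Theorem \ref{mainNIP}.

\section{The division ring and further remarks}\label{ring}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m=2d$, write $\Delta=\{\dd_1,\dots,\dd_d,\dd_1',\dots,\dd_d'\}$, and choose $K$ so that its field of constants $C_K$ contains $k$. On $K((h))$ define
$$a\star b=\sum_{\alpha\in\ZZ_{\geq0}^d}\frac{h^{|\alpha|}}{\alpha!}\,\dd'^{\,\alpha}(a)\,\dd^\alpha(b).$$
This product is $C_K((h))$-bilinear and has identity $1$. It is associative: by the Leibniz rule, both $(a\star b)\star c$ and $a\star(b\star c)$ are obtained by applying
$$\exp\Big(h\sum_i(\dd_i'\otimes\dd_i\otimes1+\dd_i'\otimes1\otimes\dd_i+1\otimes\dd_i'\otimes\dd_i)\Big)$$
to $a\otimes b\otimes c$ and multiplying out. For $a\neq0$ we have $a\star(1/a)\in1+hK[[h]]$, and every element of this set has a $\star$-inverse, given by a geometric series. So every nonzero element has a right inverse, and $D=(K((h)),+,\star)$ is a division ring.

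The restriction of $\star$ to $K[[h]]$ is one of the functions of $\KK$, and for nonzero $a,b$ we have
$$a\star b=\pi(a)\pi(b)\Big(\frac a{\pi(a)}\star\frac b{\pi(b)}\Big).$$
Hence $D$ is definable in $\KK$, and it is NIP by Theorem \ref{nip}.

As $K$ is differentially closed, it contains elements $x_j,y_j$ with $\dd_ix_j=\dd_i'y_j=\delta_{ij}$ and $\dd_i'x_j=\dd_iy_j=0$. For all $b\in D$,
$$y_i\star b-b\star y_i=h\,\dd_ib\qquad\text{and}\qquad b\star x_i-x_i\star b=h\,\dd_i'b.$$
So the centre of $D$ is $C_K((h))$, and the powers of $x_1$ are linearly independent over it. Finally, the elements $x_i$ and $h^{-1}y_i$ satisfy the defining relations of $A_d(k)$. As this algebra is simple, it embeds in $D$.
\end{proof}

\begin{corollary}
Let $\mathfrak g$ be a finite-dimensional Lie algebra over a field $k$ of characteristic zero. The skew field of fractions of $U(\mathfrak g)$ embeds in an NIP division ring.
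\end{corollary}
\begin{proof}
By Ado's theorem, $U(\mathfrak g)\subseteq U(\mathfrak{gl}_n)$ for some $n$. The left-invariant vector fields on $\mathrm{GL}_n$ embed $U(\mathfrak{gl}_n)$ in $A_{n^2}(k)$. Now apply Theorem \ref{main} and the Ore property.
\end{proof}

\begin{remark}\
\begin{enumerate}
\item Infinite dimension over the centre is an elementary property, so there are countable examples. By \cite{HP}, every example has infinite burden.
\item The structure $\KK$ is unstable, and our results do not decide whether stable division rings of characteristic zero have finite dimension over their centre. We also make no claim about decidability of the theory of $D$.
\end{enumerate}
\end{remark}

\end{document}
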